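\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\numberwithin{equation}{section}

\newtheorem{theorema}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Linearization of energy levels with finitely many periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a smooth hypersurface close to an ellipsoid in $\R^{2n}$,
one of whose short periodic orbits has Diophantine frequencies, either
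carries infinitely many periodic orbits or is symplectomorphic to an
ellipsoid. This gives the local Diophantine case of the
$n$-or-$\infty$ conjecture, and a local version of Herman's rigidity
conjecture, in all dimensions. We also show that a Reeb flow which
generates a torus action with Diophantine frequencies is locally
determined by its periods.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the Weinstein--Moser theorem \cite{Ms1,We}, every energy level close
to a non-degenerate minimum of a Hamiltonian on $\R^{2n}$ carries at
least $n$ periodic orbits. A linear system with rationally independent
frequencies has no others. This paper is concerned with the converse:
must a level with finitely many periodic orbits be linear? We show that
the answer is yes when the frequencies are Diophantine.

For $\xi\in(0,\infty)^n$ let
\[
H_\xi(z)=\pi\sum_{j=1}^n\xi_j|z_j|^2,\qquad
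\Sigma_\xi=\{H_\xi=1\}\subset\C^n .
\]
The flow on the ellipsoid $\Sigma_\xi$ is $z_j\mapsto e^{2\pi i\xi_jt}z_j$.
Our main result is the following; the definitions come right after it.

\begin{theorema}\label{main}
Fix $n\geq2$, constants $\gamma,\tau>0$ and a compact set
$\Omega\subset(0,\infty)^n$. There exist $r$ and $\varepsilon>0$ with
the following property. Let $\xi\in\Omega$ be
$(\gamma,\tau)$-Diophantine, and let $\Sigma$ be a smooth hypersurface
which is $\varepsilon$-close to $\Sigma_\xi$ in $C^r$ and has a periodic
orbit with frequency vector $\xi$. Then either $\Sigma$ carries
infinitely many periodic orbits, or there is a smooth symplectomorphism
of $\C^n$ taking $\Sigma_\xi$ onto $\Sigma$.
\end{theorema}

In the second case $\Sigma$ carries exactly $n$ periodic orbits, and all
other motions on it are quasi-periodic. The theorem involves no twist
condition, no symmetry, and no assumption on the remaining periodic
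orbits.

A vector $\xi\in\R^d$ is {\bf $(\gamma,\tau)$-Diophantine} if
$|\langle k,\xi\rangle|\geq\gamma|k|^{-\tau}$ for all non-zero
$k\in\Z^d$. For $\tau>d-1$ almost every vector has this property for
some $\gamma$. We say that $\Sigma$ is {\bf $\varepsilon$-close} to
$\Sigma_\xi$ in $C^r$ if $\Sigma=\{H_\xi(1+f)=1\}$, where $f$ is
homogeneous of degree zero and has $C^r$-norm less than $\varepsilon$ on
the unit sphere. The flow on $\Sigma$ is the Reeb flow of
$\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$, so periods are equal to actions.
A simple periodic orbit $x$ has {\bf frequency vector} $\xi$ if its
period is $1/\xi_1$ and its linearized flow is conjugate in
$\widetilde{\operatorname{Sp}}(2n-2)$ to that of the circle
$\Sigma_\xi\cap(\C\times\{0\})$. If the components of $\xi$ are
rationally independent, all iterates of $x$ are then non-degenerate,
with Conley--Zehnder indices
\begin{equation}\label{eq:index}
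\mu(x^k)=n-1+2m(k),\qquad
m(k):=\sum_{j=1}^n\lfloor k\xi_j/\xi_1\rfloor .
\end{equation}

The existence of $x$ is only a normalization. Indeed, let $\xi^*$ have
rationally independent components. The Floquet multipliers of the circle
$\Sigma_{\xi^*}\cap(\C\times\{0\})$ are simple, non-real and of modulus
one. Hence this circle continues to an elliptic periodic orbit on every
hypersurface $\Sigma$ near $\Sigma_{\xi^*}$, and the orbit has a
frequency vector $\xi(\Sigma)$ which tends to $\xi^*$ as
$\Sigma\to\Sigma_{\xi^*}$ in $C^3$. So the real hypothesis is that
$\xi(\Sigma)$ is Diophantine. Rescaled energy levels near a minimum
converge to an ellipsoid in $C^\infty$, and therefore
Theorem~\ref{main} yields

\begin{corollary}
Let $h=H_{\xi^*}+O(|z|^3)$ be smooth near $0\in\C^n$, with $\xi^*$ as
above, and let $\xi(E)$ be the frequency vector of the first normal mode
on $E^{-1/2}\{h=E\}$. Given $\gamma$ and $\tau$, for all sufficiently
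small $E>0$ such that $\xi(E)$ is $(\gamma,\tau)$-Diophantine, the level
$\{h=E\}$ either carries infinitely many periodic orbits or is
symplectomorphic to an ellipsoid.
\end{corollary}

Two questions motivate Theorem~\ref{main}. The first is the
$n$-or-$\infty$ conjecture \cite{WHL,CGG1}, according to which a convex
hypersurface in $\R^{2n}$ carries either exactly $n$ or infinitely many
periodic orbits. For $n=2$ this is a theorem of Hofer, Wysocki and
Zehnder \cite{HWZ}. In higher dimensions \c{C}ineli, Ginzburg and
G\"urel proved the lower bound $n$, and they proved the conjecture for
non-degenerate flows when the hypersurface is centrally symmetric
\cite{CGG1} or $n=3$ \cite{CGG2}. They also showed that a convex
hypersurface with finitely many periodic orbits has the same kind of
filtered symplectic homology as an ellipsoid. They ask in \cite{CGG1}
whether the enclosed open domain is symplectomorphic to an ellipsoid, and
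suggest that this may depend on Diophantine properties. Their work on
symplectic homology is an essential ingredient of our proof.

The second question is due to Herman \cite{He}: is a smooth
area-preserving map of the disk with a single periodic point and
Diophantine rotation number smoothly conjugate to a rotation? For maps
close to a rotation this was proved by Fayad and Krikorian \cite{FK},
building on work of Herman. That result is the two-dimensional
counterpart of Theorem~\ref{main}. We are not aware of an earlier
conjugacy theorem of this kind in higher dimensions. An arithmetic
condition is needed, since Katok \cite{Ka} constructed small
perturbations of ellipsoids whose flows are ergodic and have only $n$
periodic orbits. Our result is local, and it does not settle either
question for hypersurfaces far from ellipsoids.

Let $c_1(\Sigma)\leq c_2(\Sigma)\leq\cdots$ denote the Gutt--Hutchings
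capacities \cite{GH} of the domain bounded by $\Sigma$. For $\Sigma_\xi$
they are the numbers $k/\xi_j$ listed in increasing order, so that
$c_{m(k)}(\Sigma_\xi)=k/\xi_1$. We will deduce Theorem~\ref{main} from
the fact that these values characterize the ellipsoid locally.

\begin{theorema}\label{capacities}
Given $n,\gamma,\tau,\Omega$ as in Theorem~\ref{main}, there exist $r$
and $\varepsilon>0$ with the following property. Let $\xi\in\Omega$ be
$(\gamma,\tau)$-Diophantine, let $\Sigma$ be smooth and
$\varepsilon$-close to $\Sigma_\xi$ in $C^r$, and suppose that
\begin{equation}\label{eq:cap}
c_{m(k)}(\Sigma)=k/\xi_1\quad\text{for all }k\geq1 .
\end{equation}
Then a symplectomorphism of $\C^n$ takes $\Sigma_\xi$ onto $\Sigma$.
\end{theorema}

There is a parallel statement for general contact manifolds. In their
work on relative periodic orbits, Ginzburg and Lerman
\cite[Theorem~4]{GL} showed that if a Reeb flow on a compact manifold
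generates a torus action, then every nearby Reeb flow has a periodic
orbit. Our next theorem says that in the Diophantine case a perturbation
always produces an orbit with a {\em new period}, unless it is a change
of variables.

Let the torus $\TT=\R^d/\Z^d$ act on a closed manifold $Q$ preserving a
contact form $\alpha_*$. Call $\xi\in\R^d$ {\bf positive} if
$\alpha_*(\xi_Q)>0$ everywhere. In this case $\xi_Q$ is the Reeb vector
field of
\[
\alpha_\xi:=\alpha_*/\alpha_*(\xi_Q).
\]
Every Reeb flow which generates a torus action arises in this way. The
ellipsoids correspond to $Q=S^{2n-1}$ and $\alpha_\xi=\lambda/H_\xi$. By
the {\bf periods} of a contact form we mean the periods of all its closed
Reeb orbits, simple or iterated.

\begin{theorema}\label{periods}
Fix $\gamma,\tau>0$ and a compact set $\Omega$ of positive vectors. There
exist $r$ and $\varepsilon>0$ with the following property. Let
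$\xi\in\Omega$ be $(\gamma,\tau)$-Diophantine, and let $\beta$ be a
smooth contact form on $Q$ which is $\varepsilon$-close to $\alpha_\xi$
in $C^r$. If every period of $\beta$ is a period of $\alpha_\xi$, then
$g^*\beta=\alpha_\xi$ for some diffeomorphism $g$ of $Q$.
\end{theorema}

For a free circle action this is a consequence of the normal form of
Abbondandolo and Benedetti \cite{AB}. Theorem~\ref{periods} applies to
the compact strata of contact quotients considered in \cite{GL}, where
periodic orbits are relative periodic orbits of a symmetric system. It
also shows that a Katok Finsler metric with Diophantine parameters is
locally determined, up to conjugacy of geodesic flows, by its length
spectrum.

Write $[f]$ for the average of $f\in C^\infty(Q)$ over $\TT$. Both
Theorem~\ref{capacities} and Theorem~\ref{periods} will be reduced to

\begin{theorema}\label{kam}
Fix $\gamma,\tau,\Omega$ as in Theorem~\ref{periods}, and constants
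$0<\kappa<1$ and $C_0,\delta_0>0$. There exist $r$ and $\varepsilon>0$
with the following property. Let $\xi\in\Omega$ be
$(\gamma,\tau)$-Diophantine and let $\beta=\alpha_\xi/(1+f_0)$, where
$f_0$ is smooth and $\|f_0\|_r<\varepsilon$. Suppose that
\begin{equation}\label{eq:key}
\|[f]\|_0\leq C_0\|f\|_2^{1+\kappa}
\end{equation}
whenever $\|f\|_2\leq\delta_0$ and $\alpha_\xi/(1+f)$ is the pull-back of
$\beta$ by a contactomorphism contact isotopic to the identity. Then
$g^*\beta=\alpha_\xi$ for a contactomorphism $g$ contact isotopic to the
identity.
\end{theorema}

The average $[f]$ is the obstruction at each step of a KAM iteration.
Controlling such an obstruction by a conjugacy invariant is an idea
familiar from \cite{Ms2,FK}. The main point of this paper is the
estimate \eqref{eq:key}. We obtain it by regarding the flow as a
perturbation, not of the Diophantine flow, but of a nearby {\em periodic}
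flow whose long period is adapted to the size of $f$. The extreme values
of the average of $f$ along the periodic flow are then detected by
periods, or by capacities. Periodic approximations have been used in a
related spirit by Lochak \cite{Lo} and in the proofs of strong closing
lemmas \cite{CDPT,CS}.

\subsection*{A note on notation}

Manifolds, functions and maps are $C^\infty$. We write $\xi_Q$ for the
vector field on $Q$ generated by $\xi\in\R^d$. We fix a $\TT$-invariant
Riemannian metric on $Q$ and denote the corresponding $C^s$-norms by
$\|\cdot\|_s$. The letters $C$ and $c$ stand for large and small positive
constants which may change from line to line. Unless stated otherwise,
they and the constants in $O(\cdot)$ depend only on $(Q,\alpha_*)$, the
action, the metric and $\gamma,\tau,\Omega$; a constant $C_s$ may also
depend on $s$. In particular, none of them depends on the long period
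$q$ used below.

Once $\xi$ is chosen we put $\alpha=\alpha_\xi$ and $R=\xi_Q$. The
contact vector field with $\alpha(X_u)=u$ is denoted by $X_u$. Thus
$X_1=R$, and $X_h$ is the Reeb field of $\alpha/h$ when $h>0$.

\section{Reducing periodic orbits to capacities:
Theorem~\ref{capacities} implies Theorem~\ref{main}}

\subsection{Facts about capacities}

Let $\Sigma=\{H=1\}$, where $H$ is homogeneous of degree two and has
positive definite Hessian away from the origin. We need three known
results about such hypersurfaces. The first two concern
$S^1$-equivariant symplectic homology over $\QQ$.

\begin{theorem}[\cite{GG}]\label{fact1}
If $\Sigma$ carries finitely many simple periodic orbits, then for every
$m\geq1$ the capacity $c_m(\Sigma)$ is the action of a periodic orbit
whose local equivariant symplectic homology is non-zero in degree
$n-1+2m$.
\end{theorem}

\begin{theorem}[{\cite[Corollary~D and Theorem~E]{CGG1}}]\label{fact2}
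If $\Sigma$ carries finitely many simple periodic orbits, then for every
$m\geq1$ there is exactly one periodic orbit, simple or iterated, whose
local equivariant symplectic homology is non-zero in degree $n-1+2m$.
\end{theorem}

Theorem~\ref{fact2} is proved in \cite{CGG1} for all dynamically convex
flows, degenerate or not. The flow on $\Sigma$ is dynamically convex by
\cite{HWZ}.

The third result describes the capacities by Clarke's dual action
principle. Consider the space of $H^1$-loops
$x(t)=\sum_{k\neq0}x_ke^{2\pi ikt}$ in $\C^n$ with zero mean, on which
$S^1=\R/\Z$ acts by translation of time. Let $H^*$ be the Legendre
transform of $H$, and set
\[
\A(x)=\pi\sum_kk|x_k|^2,\qquad \HH(x)=\int_0^1H^*(-i\dot x)\,dt .
\]
The Fadell--Rabinowitz index $\ind X$ of an $S^1$-space $X$ is the least
$m$ such that the $m$-th power of the generator of $H^2(BS^1;\QQ)$
vanishes in $H^*_{S^1}(X;\QQ)$; see \cite{FR}.

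\begin{theorem}[\cite{Ma}]\label{fact3}
The Gutt--Hutchings capacities coincide with the spectral invariants of
Ekeland and Hofer \cite{EH}:
\[
c_m(\Sigma)=\inf\big\{L>0\;\big|\;\ind\{\HH<L\A\}\geq m\big\}.
\]
\end{theorem}

We will use the following properties of the index. If there is an
equivariant map $X\to Y$, then $\ind X\leq\ind Y$. If $V$ is a unitary
representation of $S^1$ with no non-zero fixed vectors, its unit sphere
has index $\dim_\C V$. Finally, an invariant open subset
$U\subsetneq S(V)$ has index at most $\dim_\C V-1$. This is because
$U/S^1$ is an orbifold of dimension $2\dim_\C V-2$ without compact
components, so its top rational cohomology vanishes.

\subsection{The reduction}

Let $\Sigma$ be as in Theorem~\ref{main} and assume that it carries
finitely many simple periodic orbits. We may take $r\geq2$ and
$\varepsilon$ so small that the facts above apply. Let $x$ be the orbit
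with frequency vector $\xi$. Its iterates are non-degenerate, and by
\eqref{eq:index} their indices all have the same parity. Hence $x^k$ is a
good orbit, and its local equivariant homology is $\QQ$ in degree
$n-1+2m(k)$. By Theorem~\ref{fact2} no other orbit has local homology in
this degree. By Theorem~\ref{fact1}, therefore, $c_{m(k)}(\Sigma)$ is the
action $k/\xi_1$ of $x^k$. Thus \eqref{eq:cap} holds, and
Theorem~\ref{capacities} implies Theorem~\ref{main}.

\section{From capacities to averages:
Theorem~\ref{kam} implies Theorem~\ref{capacities}}

\subsection{Facts about Diophantine flows}

Let $\xi\in\Omega$ be $(\gamma,\tau)$-Diophantine and put
\[
\sigma=\lceil\tau\rceil+d+1,\qquad \nu=\frac1{\sigma+d+1},\qquad
\kappa=\frac\nu{2+\nu}.
\]
This is the value of $\kappa$ for which we will verify \eqref{eq:key}.

\begin{lemma}\label{cohom}
Let $\TT$ act on a closed manifold $P$ and let $v\in C^\infty(P)$ have
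$[v]=0$. Then there is $u\in C^\infty(P)$ with $\xi_Pu=v$ and
$\|u\|_s\leq C_s\|v\|_{s+\sigma}$ for all $s\geq0$.
\end{lemma}

\begin{proof}
Let $v_k(x)=\int_\TT v(\theta\cdot x)e^{-2\pi i\langle k,\theta\rangle}d\theta$.
Then $v=\sum_{k\neq0}v_k$ and $\xi_Pv_k=2\pi i\langle k,\xi\rangle v_k$.
Integration by parts gives
$\|v_k\|_s\leq C_s|k|^{-\sigma}\|v\|_{s+\sigma}$. Since
$\sum_{k\neq0}|k|^{\tau-\sigma}<\infty$, we can take
$u=\sum_{k\neq0}v_k/(2\pi i\langle k,\xi\rangle)$.
\end{proof}

\begin{lemma}\label{approx}
For every sufficiently small $\delta>0$ there are $q\geq1$ and
$p\in\Z^d$ such that
\begin{equation}\label{eq:approx}
q\leq C\delta^{\kappa-1},\qquad |\xi-p/q|\leq C\delta^{1+\kappa}.
\end{equation}
If $\Omega\subset(0,\infty)^d$, we can arrange in addition that
$p_1=q\xi_1$ and that whichever we prefer of the following two
conditions holds:
\begin{enumerate}
\item[$(+)$] $\lfloor q\xi_j\rfloor=p_j$ for all $j\geq2$;
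\item[$(-)$] $\lfloor q\xi_j\rfloor=p_j-1$ for all $j\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=\delta^{\kappa-1}$ and $\rho=L^{-\nu}$. We first show that for any
$\theta\in\R^d$ there are $t\in[L,2L]$ and $p\in\Z^d$ with
$|t\xi-p-\theta|\leq\rho$. Take a function $\varphi\geq0$ on $\TT$ with
mean one, supported in the $\rho$-ball about $\theta$, with
$\|\varphi\|_\sigma\leq C\rho^{-d-\sigma}$. Applying Lemma~\ref{cohom} to
$\varphi-1$ on $P=\TT$, we get
\[
\int_L^{2L}\varphi(t\xi)\,dt\geq L-C\rho^{-d-\sigma}=L-CL^{1-\nu}>0
\]
for small $\delta$. This proves the claim.

For the first assertion take $\theta=0$ and $q=t$, and note that
$\rho/L=L^{-1-\nu}=\delta^{1+\kappa}$. For the second take
$\theta=\pm(0,M\rho,\dots,M\rho)$, where $M=2+\max_j\xi_j/\xi_1$, and put
$q=p_1/\xi_1$. Then $|q-t|\leq\rho/\xi_1$, and hence
$\rho\leq\pm(q\xi_j-p_j)\leq2M\rho<1$ for $j\geq2$.
\end{proof}

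\subsection{Capacities near a resonant ellipsoid}

Let $p\in\Z^n$ have positive components, let $q\geq1$, and suppose that
$\xi^0=p/q$ lies in a fixed compact neighborhood of $\Omega$ in
$(0,\infty)^n$. The flow of $H_0:=H_{\xi^0}$ has period $q$. For a
function $F$ we denote its average along this flow by $\bar F$. We write
$|p|=\sum p_j$.

\begin{proposition}\label{clarke}
Let $F$ be homogeneous of degree two, with $C^2$-norm at most $\delta$ on
the unit sphere, where $0<q\delta\leq c$. Let $\Sigma=\{H_0+F=1\}$. Then
for every $z$ with $H_0(z)=1$ we have
\begin{align}
c_{|p|-n+1}(\Sigma)&\leq q\big(1-\bar F(z)+Cq\delta^2\big),\label{eq:low}\\
c_{|p|}(\Sigma)&\geq q\big(1-\bar F(z)-Cq\delta^2\big).\label{eq:top}
\end{align}
\end{proposition}

\begin{proof}
We divide the proof into three steps.

1. {\em The Legendre transform.} Let $H=H_0+F$ and write
$H^*=H_0^*+G$. The Hessians of a function and of its Legendre transform
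are mutually inverse. Hence $G$, which is homogeneous of degree two, has
Hessian $O(\delta)$ away from the origin. It follows that
\begin{equation}\label{eq:G1}
|G(w+w')-G(w)|\leq C\delta\big(|w||w'|+|w'|^2\big).
\end{equation}
Since $H_0$ is a positive definite quadratic form, we also have
\begin{equation}\label{eq:G2}
G(\nabla H_0(y))=\sup_{y'}\big(-H_0(y'-y)-F(y')\big)
=-F(y)+O(\delta^2|y|^2).
\end{equation}

2. {\em The basic estimate.} Let $\HH_0$ be the functional $\HH$
associated with $H_0$. It is comparable to $\|\dot x\|^2$, where
$\|\cdot\|$ is the $L^2$-norm. In terms of the components $x_{kj}$ of the
Fourier coefficients,
\[
B(x):=\HH_0(x)-q\A(x)
=\sum_{k,j}\frac{\pi k^2}{\xi^0_j}\Big(1-\frac{p_j}k\Big)|x_{kj}|^2 .
\]
Let $V^-$, $V^0$ and $V^+$ be the closed subspaces spanned by the modes
with $0<k<p_j$, with $k=p_j$, and by all other modes, respectively. Then
$\dim_\C V^-=|p|-n$ and $\dim_\C V^0=n$. For $k\neq0,p_j$ we have
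$|1-p_j/k|\geq1/(p_j+1)\geq c/q$. Therefore $\pm B$ is positive on
$V^\pm$, and
\begin{equation}\label{eq:gap}
\|\dot v\|^2\leq Cq|B(v)|,\qquad
q|\A(v)|\leq\HH_0(v)+|B(v)|\leq Cq|B(v)|
\end{equation}
for $v\in V^+$ and for $v\in V^-$.

Consider the loop $\ell(t)=(z_je^{2\pi ip_jt})_j$, which lies in $V^0$.
It satisfies $-i\dot\ell=q\nabla H_0(\ell)$, $\A(\ell)=q$ and
$\HH_0(\ell)=q^2$. By \eqref{eq:G2},
\[
\int_0^1G(-i\dot\ell)\,dt=-q^2\bar F(z)+O(q^2\delta^2).
\]
Let $L=q(1+b)$ with $b=O(\delta)$, and let $x=s\ell+v$ with $s\geq0$ and
$v\in V^\pm$. Using \eqref{eq:G1} we obtain
\[
\begin{split}
\HH(x)-L\A(x)={}&s^2q^2\big(-b-\bar F(z)+O(\delta^2)\big)+B(v)\\
&-bq\A(v)+O\big(\delta sq\|\dot v\|+\delta\|\dot v\|^2\big).
\end{split}
\]
By \eqref{eq:gap}, the terms $bq\A(v)$ and $\delta\|\dot v\|^2$ are
$O(q\delta)|B(v)|$. The term $O(\delta sq\|\dot v\|)$ is at most
$\frac14|B(v)|+Cs^2q^3\delta^2$. Consequently, for $q\delta$ small,
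\begin{equation}\label{eq:basic}
\Big|\HH(x)-L\A(x)+s^2q^2\big(b+\bar F(z)\big)-B(v)\Big|
\leq\tfrac12|B(v)|+C_1s^2q^3\delta^2 .
\end{equation}
The same holds if $\ell$ is replaced by any of its translates
$\ell_\theta=\ell(\cdot+\theta)$.

3. {\em Linking.} First take $b=-\bar F(z)+2C_1q\delta^2$. By
\eqref{eq:basic}, every non-zero loop $s\ell_\theta+v$ with $v\in V^-$
lies in $\{\HH<L\A\}$. The formula
$(v,se^{2\pi i\theta})\mapsto v+s\ell_\theta$ thus defines an equivariant
map from the unit sphere of $V^-\oplus\C$ to $\{\HH<L\A\}$. So this set
has index at least $|p|-n+1$, and \eqref{eq:low} follows from
Theorem~\ref{fact3}.

Next take $b=-\bar F(z)-2C_1q\delta^2$. Now \eqref{eq:basic} shows that
$\{\HH<L\A\}$ contains no loop $s\ell_\theta+v$ with $s\geq0$ and
$v\in V^+$. Projecting along $V^+$ and normalizing, we map
$\{\HH<L\A\}$ equivariantly into the unit sphere of $V^-\oplus V^0$ with
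one orbit removed. Hence its index is at most $|p|-1$, which gives
\eqref{eq:top}.
\end{proof}

\subsection{The reduction}

Identify star-shaped hypersurfaces with $Q=S^{2n-1}$ by radial
projection. Then $\{H_\xi(1+f)=1\}$ corresponds to the contact form
$\alpha/(1+f)$. A contact isotopy of $Q$ lifts to a homogeneous
Hamiltonian isotopy of $\C^n\setminus\{0\}$, and its Hamiltonian can be
cut off near the origin. So if two such forms are related by a
contactomorphism isotopic to the identity, then the hypersurfaces are
related by a symplectomorphism of $\C^n$, and they have the same
capacities.

In view of Theorem~\ref{kam}, it therefore suffices to prove
\eqref{eq:key} for every $f$ such that $\delta:=\|f\|_2$ is small and
non-zero, and $\Sigma=\{H_\xi(1+f)=1\}$ satisfies \eqref{eq:cap}.

Choose $p$ and $q$ by Lemma~\ref{approx}, with $p_1=q\xi_1$. Write
$H_\xi(1+f)=H_0+F$, so that
\[
F=H_\xi f+(H_\xi-H_0).
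\]
By \eqref{eq:approx} the second term is $O(\delta^{1+\kappa})$ in $C^2$
on the unit sphere. Hence $F$ is $O(\delta)$ in $C^2$. Moreover
$q\delta=O(\delta^\kappa)$ and $q\delta^2=O(\delta^{1+\kappa})$, so
Proposition~\ref{clarke} applies.

If $p$ satisfies $(+)$, then $m(p_1)=|p|$, and \eqref{eq:cap} with
$k=p_1$ gives $c_{|p|}(\Sigma)=q$. By \eqref{eq:top},
$\bar F\geq-C\delta^{1+\kappa}$ everywhere on $\{H_0=1\}$. The average of
$\bar F$ over $\TT$ is $[F]=H_\xi[f]+(H_\xi-H_0)$. We conclude that
$[f]\geq-C\delta^{1+\kappa}$.

If instead $p$ satisfies $(-)$, then $m(p_1)=|p|-n+1$ and
$c_{|p|-n+1}(\Sigma)=q$. In the same way \eqref{eq:low} gives
$[f]\leq C\delta^{1+\kappa}$. Both choices of $p$ are available, and
$[f]$ does not depend on the choice. This proves \eqref{eq:key}, and so
Theorem~\ref{kam} implies Theorem~\ref{capacities}.

\section{From periods to averages:
Theorem~\ref{kam} implies Theorem~\ref{periods}}

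\subsection{Perturbations of Reeb flows with a long period}

We return to a general manifold $Q$. Let $p\in\Z^d$, $q\geq1$ and
$\xi^0=p/q$. Denote by $e_t$ the flow of $\xi^0_Q$. It is $q$-periodic
and preserves $\alpha$ and the metric. The Reeb field of
$\beta=\alpha/(1+f)$ is
\[
X_{1+f}=\xi^0_Q+X_F,\qquad F=f+\alpha\big((\xi-\xi^0)_Q\big).
\]
As before, $\bar F$ is the average of $F$ along $e_t$.

The next proposition is a form of the classical perturbation argument for
periodic flows; see \cite{Gi,Ke,Ms1,We}. We prove it in full because we
need constants which do not depend on $q$.

\begin{proposition}\label{shoot}
Suppose that $\|f\|_2+|\xi-\xi^0|\leq\delta$ and $\eta:=q\delta\leq c$.
Then there is a smooth function $A$ on $Q$ such that
\begin{enumerate}
\item every critical value of $A$ is a period of $\beta$;
\item $|A-q(1-\bar F)|\leq C\eta^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
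Let $\phi_t$ be the Reeb flow of $\beta$ and write $\phi_t=e_t\circ y_t$.
The isotopy $y_t$ is generated by $Y_t=(e_{-t})_*X_F$. Since $e_t$ is an
isometry, $Y_t$ is $O(\delta)$ in $C^1$ uniformly in $t$. By Gronwall's
inequality, $y_t$ is $O(\eta)$-close to the identity in $C^1$ for
$0\leq t\leq2q$.

For $s$ in a small fixed interval about $0$ we have
$\phi_{q+s}=e_s\circ y_{q+s}$. Thus the function
\[
(x,s)\mapsto\alpha_x\big(\exp_x^{-1}\phi_{q+s}(x)\big)
\]
is $O(\eta)$-close in $C^1$ to $\alpha_x(\exp_x^{-1}e_s(x))$. The latter
function vanishes for $s=0$, and its $s$-derivative there is
$\alpha(\xi^0_Q)=1+O(\delta)$. By the implicit function theorem the
former function vanishes along the graph of a smooth function $s(x)$
with $\|s\|_1=O(\eta)$. We obtain
\[
\phi_{q+s(x)}(x)=\exp_xw(x),\qquad w(x)\in\ker\alpha_x,\qquad
\|w\|_1=O(\eta).
\]
Let $\chi_x(u)=\exp_x(uw(x))$ for $0\leq u\leq1$, and define
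\[
A(x)=q+s(x)-\int_{\chi_x}\beta .
\]
This is the integral of $\beta$ over the loop which follows the Reeb flow
from $x$ for time $q+s(x)$ and returns along $\chi_x$.

The first variation of the integral of $\beta$ over a loop is the
integral of $d\beta$ evaluated on the variation field and the velocity.
The Reeb trajectory contributes nothing. Hence for $v\in T_xQ$
\[
dA(v)=-\int_0^1d\beta(J_v,\dot\chi_x)\,du ,
\]
where $J_v$ is the variation field of $\chi_x$. In a parallel frame along
$\chi_x$ we have $\dot\chi_x=w(x)$, $J_v=v+O(\eta|v|)$ and
$d\beta=d\alpha_x+O(\eta)$. Therefore
\[
dA(v)=-d\alpha\big(v,w(x)\big)+O\big(\eta|v||w(x)|\big).
\]
Since $d\alpha$ is non-degenerate on $\ker\alpha$ and $\eta$ is small,
$w$ vanishes at every critical point $x$ of $A$. Such a point is
periodic with period $q+s(x)=A(x)$. This proves (1).

To prove (2), fix $x$ and put $s=s(x)$. Consider the loop made of the
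path $y_t(x)$ for $0\leq t\leq q+s$, the path $e_u(y_{q+s}(x))$ with $u$
running from $0$ to $s$, and $\chi_x$ traversed backwards. Its length is
$O(\eta)$, so the integral of $\alpha$ over it is $O(\eta^2)$. The first
path contributes
\[
\int_0^{q+s}F\big(e_t(y_t(x))\big)\,dt=q\bar F(x)+O(\eta^2),
\]
because $\|F\|_1=O(\delta)$ and $y_t(x)$ stays within $O(\eta)$ of $x$.
The second contributes $s(1+O(\delta))=s+O(\eta^2)$. Since
$w(x)\in\ker\alpha_x$, the integrals of both $\alpha$ and $\beta$ over
$\chi_x$ are $O(\eta^2)$. Hence $s=-q\bar F(x)+O(\eta^2)$, and (2)
follows.
\end{proof}

\subsection{The reduction}

Let $\beta$ be as in Theorem~\ref{periods}. By Gray's theorem, after
applying a diffeomorphism and giving up two derivatives in the smallness
assumption, we may suppose that $\beta=\alpha/(1+f_0)$. Periods are
invariant under diffeomorphisms. By Theorem~\ref{kam}, it is thus enough
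to prove \eqref{eq:key} for every $f$ such that $\delta:=\|f\|_2$ is
small and non-zero, and all periods of $\alpha/(1+f)$ are periods of
$\alpha$.

Choose $p$ and $q$ satisfying \eqref{eq:approx}. Then
$|\xi-\xi^0|\leq\delta$ and $q\delta=O(\delta^\kappa)$, so
Proposition~\ref{shoot} applies with $2\delta$ in place of $\delta$. Let
$t$ be the maximum or the minimum of $A$. Then $|t-q|=O(\delta^\kappa)$,
and $t$ is a period of $\alpha$. Hence there is a point $x\in Q$ fixed by
$\exp\zeta\in\TT$, where
\[
\zeta=t\xi-p=(t-q)\xi+q(\xi-\xi^0)=O(\delta^\kappa).
\]
The action of $\TT$ has only finitely many isotropy groups. So for small
$\delta$ the vector $\zeta$ lies in the Lie algebra of the isotropy group
of $x$, that is, $\zeta_Q(x)=0$. Applying $\alpha$ to this equation gives
\[
|t-q|\leq Cq|\xi-\xi^0|\leq Cq\delta^{1+\kappa}.
\]
As this holds for both extreme values of $A$, part (2) of the proposition
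yields
\[
\|\bar F\|_0\leq C(\delta^{1+\kappa}+q\delta^2)\leq C\delta^{1+\kappa}.
\]
Finally, $[F]=[\bar F]$ and $F-f=O(\delta^{1+\kappa})$. This proves
\eqref{eq:key}, and so Theorem~\ref{kam} implies Theorem~\ref{periods}.

\section{Small averages and conjugacy: proof of Theorem~\ref{kam}}

We use the standard interpolation inequalities
\[
\|f\|_s\leq C_r\|f\|_0^{1-s/r}\|f\|_r^{s/r},\qquad 0\leq s\leq r,
\]
and linear smoothing operators $S_N$, $N\geq1$, on $C^\infty(Q)$ with
\[
\|S_Nf\|_r\leq C_rN^{r-s}\|f\|_s,\qquad
\|f-S_Nf\|_s\leq C_rN^{s-r}\|f\|_r,\qquad 0\leq s\leq r;
\]
see \cite{Ha}. One step of the iteration is described by the following
lemma.

\begin{lemma}\label{step}
Suppose that $\|f\|_1\leq1/2$ and $N^{\sigma+2}\|f\|_0\leq c$. Then there
is a function $u$ such that the time-one map of $X_u$ pulls back
$\alpha/(1+f)$ to $\alpha/(1+f_+)$, where for all $s\geq1$
\begin{align}
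\|u\|_s&\leq C_s\|f\|_{s+\sigma},\label{eq:u}\\
\|f_+\|_s&\leq C_sN^{\sigma+1}\|f\|_s,\label{eq:high}\\
\|f_+\|_0&\leq\|[f]\|_0+C_sN^{-s}\|f\|_s
 +CN^{\sigma+1}\|f\|_0\|f\|_1.\label{eq:small}
\end{align}
\end{lemma}

\begin{proof}
Let $v=S_Nf-[S_Nf]$ and solve $Ru=v$ by Lemma~\ref{cohom}. Then
\eqref{eq:u} holds, $\|v\|_s\leq C_s\|f\|_s$, and
\begin{equation}\label{eq:uN}
\|u\|_{s+1}\leq C_sN^{\sigma+1}\|f\|_s\quad(s\geq0),\qquad
\|u\|_2\leq CN^{\sigma+2}\|f\|_0\leq1 .
\end{equation}

Let $g_t$ be the flow of $X_u$, and define linear operators $U_t$ by
$g_t^*X_h=X_{U_th}$. For $h>0$ this means that
$g_t^*(\alpha/h)=\alpha/U_th$. Since $L_{X_u}\alpha=(Ru)\alpha$, the
$U_t$ form a one-parameter group with generator
\[
Dh=X_uh-(Ru)h .
\]
The coefficients of $D$ have $C^s$-norm at most $C_s\|u\|_{s+1}$. We
differentiate the transport equation $\partial_tU_th=DU_th$ and apply the
product estimates and Gronwall's inequality. For $0\leq t\leq1$ this
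gives $\|U_th\|_0\leq C\|h\|_0$ and $\|U_th\|_1\leq C\|h\|_1$, and then
\begin{equation}\label{eq:U1}
\|U_th\|_s\leq C_s\big(\|h\|_s+\|u\|_{s+1}\|h\|_1\big).
\end{equation}
In addition,
\begin{equation}\label{eq:U2}
\|U_th-h\|_0\leq C\|Dh\|_0\leq C\|u\|_1\|h\|_1 .
\end{equation}

We have $1+f_+=U_1(1+f)$ and $D1=-v$. Hence
\[
f_+=U_1f-\int_0^1U_tv\,dt .
\]
Now \eqref{eq:high} follows from \eqref{eq:U1} and \eqref{eq:uN}. By
\eqref{eq:U2} and \eqref{eq:uN},
\[
\|f_+-(f-v)\|_0\leq CN^{\sigma+1}\|f\|_0\|f\|_1 .
\]
Since $f-v=[f]+(f-S_Nf)-[f-S_Nf]$, we obtain \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kam}]
In this proof $\kappa\in(0,1)$ is arbitrary, and constants may also
depend on $\kappa$ and $C_0$. Put
\[
\theta=\frac\kappa4,\qquad a=\frac\theta{2(\sigma+2)},
\]
and fix an integer $r\geq3/a$. Then $4/r\leq\theta/3$, and therefore
$(1-4/r)(1+\kappa)\geq1+2\theta$. Let
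\[
\varepsilon_0=\varepsilon,\qquad
\varepsilon_{j+1}=\varepsilon_j^{1+\theta},\qquad
N_j=\varepsilon_j^{-a},
\]
so that $N_j^{\sigma+2}=\varepsilon_j^{-\theta/2}$. Starting with $f_0$,
we apply Lemma~\ref{step} to $f_j$ and $N_j$ to produce $u_j$ and
$f_{j+1}$. There are three things to check.

1. We claim that, for $\varepsilon$ small, the iteration can be continued
indefinitely and
\begin{equation}\label{eq:ind}
\|f_j\|_0\leq\varepsilon_j,\qquad\|f_j\|_r\leq\varepsilon_j^{-1}.
\end{equation}
These inequalities hold for $j=0$. Assume them for some $j$. By
interpolation,
\[
\|f_j\|_2\leq C\varepsilon_j^{1-4/r}\leq\min(\delta_0,1/2).
\]
Also $N_j^{\sigma+2}\|f_j\|_0\leq\varepsilon_j^{1-\theta/2}$ is small, so
the lemma applies. By construction $\alpha/(1+f_j)$ is the pull-back of
$\beta$ by a contactomorphism isotopic to the identity. Hence
\eqref{eq:key} gives $\|[f_j]\|_0\leq C\varepsilon_j^{1+2\theta}$. Using
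\eqref{eq:small} and \eqref{eq:high} with $s=r$, we find
\begin{align*}
\|f_{j+1}\|_0&\leq C\big(\varepsilon_j^{1+2\theta}+\varepsilon_j^{2}
 +\varepsilon_j^{2-\theta/2-4/r}\big)
 \leq C\varepsilon_j^{1+2\theta}\leq\varepsilon_{j+1},\\
\|f_{j+1}\|_r&\leq C\varepsilon_j^{-1-\theta/2}\leq\varepsilon_{j+1}^{-1}.
\end{align*}
This proves the claim.

2. Next we show that $f_j$ and $u_j$ tend to zero rapidly in every norm.
Fix $s\geq1$ and let $M_j=\varepsilon_j\|f_j\|_{4s}$. By \eqref{eq:high},
$M_{j+1}\leq C_s\varepsilon_j^{\theta/2}M_j$, so the sequence $M_j$ is
bounded. Interpolating between $C^0$ and $C^{4s}$ and using
\eqref{eq:ind}, we see that $\varepsilon_j^{-1/2}\|f_j\|_s$ is bounded.
This holds for every $s$. By \eqref{eq:u}, the sequence
$\varepsilon_j^{-1/2}\|u_j\|_s$ is also bounded for every $s$.

3. Let $g_j$ be the time-one map of $X_{u_j}$ and put
$G_j=g_0\circ\cdots\circ g_{j-1}$. Then $G_j^*\beta=\alpha/(1+f_j)$.
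Choose a smooth function $\psi$ supported in $(0,1/2)$ with integral one,
and consider the time-dependent contact vector field
\[
Z_t=-\sum_{j\geq0}2^j\,\psi\big(2^j(t-1)+1\big)\,X_{u_j},
\qquad 0\leq t\leq1 .
\]
The $j$-th term is supported in the interval $(1-2^{-j},1-2^{-j-1})$.
Since $\varepsilon_j$ decays faster than any exponential, step~2 shows
that $Z_t$ is smooth on $[0,1]\times Q$. Its flow at time $1-2^{-j}$ is
$G_j^{-1}$. Hence $G_j$ converges in $C^\infty$ to a contactomorphism $g$
which is contact isotopic to the identity. As $f_j\to0$, we have
$g^*\beta=\alpha$.
\end{proof}

\begin{remark}
Suppose that a compact group $K$ acts on $Q$, commutes with $\TT$, and
preserves $\alpha_*$ and $\beta$. Averaging the operators $S_N$ over $K$
makes all the functions $u_j$ invariant. In Theorems~\ref{periods} and
\ref{kam} the conjugacy can then be chosen $K$-equivariant, with
$\varepsilon$ depending also on the action of $K$. It therefore descends
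to the contact quotients and matches the relative periodic orbits. Our
argument does not cover the case in which the periods are only known on
a singular contact quotient.
\end{remark}

\end{document}
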